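\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\title{Chv\'atal Rank in the Unit Cube: A Tight Quadratic Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Chv\'atal rank of a polytope is the number of rounds of Gomory--Chv\'atal cuts needed to reach its integer hull. For polytopes in $[0,1]^n$, Eisenbrand and Schulz proved in 1999 that the rank is $O(n^2\log n)$, and Rothvo\ss{} and Sanit\`a showed in 2013 that it can be $\Omega(n^2)$.

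We close this gap by proving that the rank is at most $34n^2$. The proof uses a count of distinct subset sums to show that every direction in $\R^n$ has good integer approximations at all but a few scales. We also determine the order of the largest possible rank in terms of the dimensions of the polytope and of its integer hull.

The same count improves the weight reduction theorem of Frank and Tardos. The signs of a linear form on all integer vectors of $\ell_1$-norm at most $N$ can be reproduced, in polynomial time, by integer weights of size $2^{O(n^2)}N^{3n}$ in place of $2^{O(n^3)}N^{O(n^2)}$.
\end{abstract}

\section{Introduction}

Rounding is the basic inference of integer programming. If an inequality $c\cdot x\le\gamma$ with $c\in\Z^n$ holds on a polytope, then $c\cdot x\le\lfloor\gamma\rfloor$ holds on its integer points. These cuts go back to Gomory \cite{Gom58}, and Chv\'atal \cite{Chv73} proved that finitely many rounds of them always produce the convex hull of the integer points. This paper is about how many rounds are needed when the variables are binary.

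Let $P\subseteq\R^n$ be a polytope, or more generally a compact convex set. Its \emph{integer hull} is $P_I=\conv(P\cap\Z^n)$, and its \emph{Chv\'atal closure} is
\[
P'=\Bigl\{x\in P:\ c\cdot x\le\bigl\lfloor\max_{y\in P}c\cdot y\bigr\rfloor\ \text{ for all }c\in\Z^n\Bigr\},
\]
with $\emptyset'=\emptyset$. The closure is compact and convex, it contains $P_I$, and $P\subseteq Q$ implies $P'\subseteq Q'$. Put $P^{(0)}=P$ and $P^{(t+1)}=(P^{(t)})'$. The \emph{Chv\'atal rank} $\rk(P)$ is the least $t$ with $P^{(t)}=P_I$. It is unbounded already for triangles in the plane, but inside the unit cube it is bounded in terms of the dimension.

\begin{question}\label{q:rank}
What is the order of the largest Chv\'atal rank of a polytope $P\subseteq[0,1]^n$?
\end{question}

The first polynomial upper bound, $O(n^3\log n)$, was proved by Bockmayr, Eisenbrand, Hartmann and Schulz \cite{BEHS99}. Eisenbrand and Schulz \cite{ES03} reduced it to
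\[
\rk(P)\le O(n^2\log n),
\]
which to our knowledge has remained the best bound. In the other direction, Chv\'atal, Cook and Hartmann \cite{CCH89} gave polytopes of rank $n$. The constant factor was raised in \cite{ES03,PS11}, and then Rothvo\ss{} and Sanit\`a \cite{RS17} constructed polytopes in $[0,1]^n$ of rank $\Omega(n^2)$.

We show that their construction is optimal up to a constant factor.

\begin{theorem}[Main Theorem]\label{thm:main}
Every compact convex set $P\subseteq[0,1]^n$ satisfies
\[
\rk(P)\le 34n^2.
\]
\end{theorem}

\begin{corollary}[from Theorem~\ref{thm:main} and \cite{RS17}]
The largest Chv\'atal rank of a polytope in $[0,1]^n$ is $\Theta(n^2)$.
\end{corollary}

\paragraph*{Binary digits vs.~subset sums.}
Eisenbrand and Schulz derive an inequality with normal $c$ by revealing the binary digits of $c$ one at a time. Each normal in their sequence is twice the previous one plus an error vector, and a step costs a number of rounds proportional to the $\ell_1$-norm of that error. The error can have norm about $n$, and a facet normal can have about $n\log n$ digits in each coordinate. This accounts for their bound.

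We keep this framework and choose the intermediate normals differently, so that the \emph{total} error does not depend on the size of $c$.

\begin{lemma}[Scaling lemma]\label{lem:scaling}
Let $c\in\Z^n$ be nonzero. There are an integer $0\le T\le\log_3\|c\|_\infty+1$, vectors $c_0,\ldots,c_T\in\Z^n$ with $c_T=c$, and positive reals $\rho_0,\ldots,\rho_T$ such that, with $c_{-1}=0$,
\[
\sum_{s=0}^{T}\|c_s-\rho_sc_{s-1}\|_\infty\le 14n.
\]
\end{lemma}

The vectors $c_s$ are integer points near the ray through $c$, with $\|c_s\|_\infty$ of order $3^s$. Dirichlet's theorem gives integer points close to this ray, but it does not place one in a prescribed range of lengths, and some ranges contain none. We have to show that such ranges are rare.

For this we adapt an argument of Hambardzumyan, Lovett and Shirley \cite{HLS25} from their work on the log-rank conjecture. They take a maximal set of columns of a Boolean matrix whose subset sums are distinct. Counting shows that the set is small when the rank is small, and maximality writes each remaining column as a $\pm1$-combination of the chosen ones. We apply the same two steps to the points $3^su$ of the torus $\R^n/\Z^n$, where $u$ is the direction of $c$, and we ask for the subset sums to be separated. A $\pm1$-combination of distinct powers of $3$ is comparable to its largest term, so the resulting approximation has the length we need.

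Pigeonhole arguments on subset sums have other uses in optimization, such as the integer Carath\'eodory bound of Eisenbrand and Shmonin \cite{ESh06}. Simultaneous Diophantine approximation was linked to Chv\'atal rank in \cite{RS17}, where it gives the lower bound.

\paragraph*{Weight reduction.}
Given $w\in\Q^n$ and a positive integer $N$, the algorithm of Frank and Tardos \cite{FT87} finds in polynomial time a vector $\bar w\in\Z^n$ with
\[
\|\bar w\|_\infty\le 2^{4n^3}(N+1)^{n(n+2)}
\]
such that $\sign(\bar w\cdot b)=\sign(w\cdot b)$ for all $b\in\Z^n$ with $\|b\|_1\le N$. It is a standard tool for strongly polynomial algorithms and for kernelization. Our bound on the number of exceptional scales saves a factor of order $n$ in both exponents.

\begin{theorem}\label{thm:weights}
There is a deterministic polynomial-time algorithm that, given $w\in\Q^n$ and a positive integer $N$, finds $\bar w\in\Z^n$ with
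\[
\|\bar w\|_\infty\le 2^{O(n^2)}N^{3n}
\]
such that $\sign(\bar w\cdot b)=\sign(w\cdot b)$ for all $b\in\Z^n$ with $\|b\|_1\le N$.
\end{theorem}

Frank and Tardos make up to $n$ simultaneous approximations and pay for each separately, whereas we bound the combined cost. Jiang \cite{Jia23} obtained a saving of a similar kind, by a different method, for the number of oracle calls in convex minimization.

\paragraph*{Low-dimensional sets.}
The proof of Theorem~\ref{thm:main} gives more when $P$ or $P_I$ has small dimension. If these dimensions are $d$ and $k$, then the rank is $O(d+(k+1)^2)$ regardless of $n$, and both terms are necessary.

\paragraph*{Organization.}
Section~\ref{sec:main} proves Lemma~\ref{lem:scaling} and Theorem~\ref{thm:main}. Section~\ref{sec:weights} makes the approximation step algorithmic and proves Theorem~\ref{thm:weights}. Section~\ref{sec:dim} treats low-dimensional sets.

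\section{Proof of the Main Theorem}\label{sec:main}

\paragraph*{Independent sets of scales.}
Fix $u\in\R^n$. For $y\in\R^n$ write $\dist(y)=\min_{z\in\Z^n}\|y-z\|_\infty$. A \emph{scale} is an integer $s\ge0$. To each scale we attach
\[
I_s=\Bigl\{\lambda\in\Z:\ \frac{3^s}{2}<\lambda<\frac{3^{s+1}}{2}\Bigr\}
\qquad\text{and}\qquad
\delta_s=\min_{\lambda\in I_s}\dist(\lambda u).
\]
The sets $I_s$ partition the positive integers, $I_0=\{1\}$, and $0\le\delta_s\le1/2$.

For a finite set $A$ of scales let $\lambda(A)=\sum_{s\in A}3^s$. Given $0<\delta<1$, say that a finite set $S$ of scales is \emph{$\delta$-independent} if
\[
\dist\bigl(\lambda(A)u-\lambda(B)u\bigr)\ge\delta\qquad\text{for all distinct }A,B\subseteq S.
\]

\begin{claim}\label{cl:size}
A $\delta$-independent set $S$ has at most $n\log_2(1/\delta)$ elements.
\end{claim}

\begin{proof}
In the torus $\R^n/\Z^n$, center an open cube of side $\delta$ at $\lambda(A)u$ for each $A\subseteq S$. These $2^{|S|}$ cubes are pairwise disjoint, and each has volume $\delta^n$. Hence $2^{|S|}\delta^n\le1$.
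\end{proof}

\begin{claim}\label{cl:scales}
For every $0<\delta<1$, at most $n\log_2(1/\delta)$ scales $s$ satisfy $\delta_s\ge\delta$.
\end{claim}

\begin{proof}
Start from $S=\emptyset$, go through the scales in increasing order, and add a scale to $S$ whenever this keeps $S$ $\delta$-independent. By Claim~\ref{cl:size}, at most $n\log_2(1/\delta)$ scales are ever added. It suffices to show that $\delta_s<\delta$ for every rejected scale $s$.

Let $S\subseteq\{0,\ldots,s-1\}$ be the current set when $s$ is rejected. There are distinct $A,B\subseteq S\cup\{s\}$ such that $\lambda=\lambda(A)-\lambda(B)$ has $\dist(\lambda u)<\delta$. Deleting $A\cap B$ from both sets leaves $\lambda$ unchanged, so we may take them disjoint. One of them contains $s$, since $S$ is $\delta$-independent, and by symmetry we may assume it is $A$. Then
\[
|\lambda-3^s|\le\sum_{j<s}3^j<\frac{3^s}{2}.
\]
Thus $\lambda\in I_s$ and $\delta_s<\delta$.
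\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scaling}]
Let $M=\|c\|_\infty$ and $u=c/M$. Let $T$ be the scale with $M\in I_T$, so that $T\le\log_3M+1$. By Claim~\ref{cl:scales}, the $j$-th largest of $\delta_0,\ldots,\delta_T$ is at most $2^{-j/n}$. It is also at most $1/2$. Therefore
\[
\sum_{s=0}^T\delta_s\le\frac n2+\sum_{j>n}2^{-j/n}
=\frac n2+\frac{1}{2(2^{1/n}-1)}\le\frac n2+\frac{n}{2\ln2}<1.3\,n.
\]
For $0\le s\le T$ choose $\lambda_s\in I_s$ and $c_s\in\Z^n$ with $\|\lambda_su-c_s\|_\infty=\delta_s$. Since $\delta_T=0$, we may take $\lambda_T=M$ and $c_T=c$. The integer vector $c_0$ is within $1/2$ of $u$, so $\|c_0\|_\infty\le1$. Set $\rho_0=1$, and for $s\ge1$ set $\rho_s=\lambda_s/\lambda_{s-1}<9$. For $s\ge 1$ we have
\[
\|c_s-\rho_sc_{s-1}\|_\infty
=\|(c_s-\lambda_su)-\rho_s(c_{s-1}-\lambda_{s-1}u)\|_\infty\le\delta_s+9\delta_{s-1}.
\]
The sum in the lemma is thus at most $1+13n\le14n$.
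\end{proof}

\paragraph*{From approximations to cuts.}
We next recall that cuts for a face extend to the whole set. This is the classical rotation argument \cite{Chv73,Sch80}; see \cite{DDV14} for compact convex sets. We prove the form that we use.

\begin{claim}\label{cl:face}
Let $P$ be compact and convex, and suppose that $a\cdot x\le\beta$ holds on $P$, where $a\in\Z^n$ and $\beta\in\Z$. Let $F=\{x\in P:a\cdot x=\beta\}$. Then $P^{(t)}\cap F\subseteq F^{(t)}$ for all $t\ge0$.
\end{claim}

\begin{proof}
Assume that $F\neq\emptyset$, and consider first $t=1$. Let $c\in\Z^n$ and $\gamma=\lfloor\max_{x\in F}c\cdot x\rfloor$. The compact set $\{x\in P:c\cdot x\ge\gamma+1\}$ misses $F$, so on this set $\beta-a\cdot x$ is bounded below by a positive constant. Hence, for a large positive integer $L$,
\[
(La+c)\cdot x<L\beta+\gamma+1\qquad\text{for all }x\in P.
\]
As $P$ is compact, $(La+c)\cdot x\le L\beta+\gamma$ holds on $P'$. On $P'\cap F$ this reads $c\cdot x\le\gamma$. Since $c$ was arbitrary, $P'\cap F\subseteq F'$.

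Applying this case to $P^{(t)}$ gives $P^{(t+1)}\cap F\subseteq(P^{(t)}\cap F)'$, and the claim follows by induction.
\end{proof}

A \emph{ladder of length $\ell$} for $P$ is a sequence of inequalities $a_i\cdot x\le\beta_i$, for $0\le i\le\ell$, with $a_i\in\Z^n$ and $\beta_i\in\Z$, such that:
\begin{itemize}
\item the inequality with $i=0$ holds on $P$;
\item all the inequalities hold on $P\cap\Z^n$;
\item for $i\ge1$, every $x\in P$ with $a_{i-1}\cdot x\le\beta_{i-1}$ satisfies $a_i\cdot x\le\beta_i+1$.
\end{itemize}
A ladder for $P$ is also a ladder for every subset of $P$. The next claim uses the induction over faces of the cube from \cite{BEHS99,ES03}. We run it one rung at a time, so that the dimension is paid for only once.

\begin{claim}\label{cl:ladder}
Let $P\subseteq[0,1]^n$ be a compact convex set of dimension at most $d$, where $d\ge0$. The last inequality of any ladder of length $\ell$ for $P$ holds on $P^{(d+2\ell)}$.
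\end{claim}

\begin{proof}
We prove by induction on $d$, and for fixed $d$ by induction on $i$, that for $1\le i\le\ell$,
\begin{equation}\label{eq:strict}
a_i\cdot x<\beta_i+1\qquad\text{on }P^{(d+2i-1)}.
\end{equation}
By compactness and one more round of cuts, \eqref{eq:strict} implies
\begin{equation}\label{eq:weak}
a_i\cdot x\le\beta_i\qquad\text{on }P^{(d+2i)}.
\end{equation}
Note that \eqref{eq:weak} also holds for $i=0$, and that the case $i=\ell$ is the claim.

If $P$ has at most one point, then $P'=P\cap\Z^n$ and \eqref{eq:strict} holds. This covers $d=0$. Otherwise, choose a coordinate $x_j$ that is not constant on $P$. The sets $P_0=P\cap\{x_j=0\}$ and $P_1=P\cap\{x_j=1\}$ have dimension at most $d-1$.

Let $Q=P^{(d+2i-2)}$. By \eqref{eq:weak} for $i-1$ and the definition of a ladder, $a_i\cdot x\le\beta_i+1$ holds on $Q$. Let $F$ be the set of points of $Q$ where equality holds. For $e\in\{0,1\}$, Claim~\ref{cl:face} gives
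\[
Q\cap P_e\subseteq P_e^{((d-1)+2i-1)},
\]
and on the right-hand set $a_i\cdot x<\beta_i+1$, by induction on $d$. Hence $0<x_j<1$ on $F$. Since $F$ is compact, the cut $x_j\le0$ shows that $F'=\emptyset$. Applying Claim~\ref{cl:face} to $Q$ and $F$, we get $Q'\cap F=\emptyset$. This is \eqref{eq:strict}.
\end{proof}

\begin{claim}\label{cl:depth}
Let $P\subseteq[0,1]^n$ be a compact convex set of dimension $d$ with $P_I\ne\emptyset$. Let $c\in\Z^n$ be a nonzero vector with at most $r$ nonzero entries. Then $c\cdot x\le\max_{y\in P_I}c\cdot y$ holds on $P^{(t)}$ for every integer
\[
t\ge d+28r^2+2\log_3\|c\|_\infty+4.
\]
In particular, if $\|c\|_\infty\le r^{r/2}$, then it holds on $P^{(d+33r^2)}$.
\end{claim}

\begin{proof}
Apply Lemma~\ref{lem:scaling} in the coordinates where $c$ is nonzero, and extend the vectors $c_s$ by zeros. Put $e_s=c_s-\rho_sc_{s-1}$ and $g_s=\|e_s\|_1$. Then $\sum_{s=0}^Tg_s\le14r^2$. For $-1\le s\le T$ let $\alpha_s=\max_{y\in P_I}c_s\cdot y$, which is an integer.

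Let $0\le s\le T$, and let $z\in P\cap\Z^n$ attain $\alpha_{s-1}$. If $x\in P$ satisfies $c_{s-1}\cdot x\le\alpha_{s-1}$, then
\begin{equation}\label{eq:gap}
c_s\cdot x-\alpha_s\le c_s\cdot(x-z)=\rho_s\,c_{s-1}\cdot(x-z)+e_s\cdot(x-z)\le g_s,
\end{equation}
because $\|x-z\|_\infty\le1$. Begin with the trivial inequality $c_{-1}\cdot x\le0$. For $s=0,\ldots,T$ in turn, append
\[
c_s\cdot x\le\alpha_s+\lfloor g_s\rfloor,\qquad
c_s\cdot x\le\alpha_s+\lfloor g_s\rfloor-1,\qquad\ldots,\qquad
c_s\cdot x\le\alpha_s.
\]
By \eqref{eq:gap}, the result is a ladder for $P$. Its length is
\[
\sum_{s=0}^T(\lfloor g_s\rfloor+1)\le14r^2+\log_3\|c\|_\infty+2,
\]
so Claim~\ref{cl:ladder} gives the first statement. The second follows from $r\log_3r+4\le5r^2$.
\end{proof}

The last ingredient is the standard bound on the coefficients of a $0/1$ polytope.

\begin{claim}\label{cl:coefficients}
The convex hull $Q$ of a nonempty subset of $\{0,1\}^r$ is the solution set of a system of inequalities whose normals are nonzero vectors $c\in\Z^r$ with $\|c\|_\infty\le r^{r/2}$.
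\end{claim}

\begin{proof}
Let $k=\dim Q$. Take $k$ linearly independent differences of vertices, and complete them to a basis of $\R^r$ by a set $E$ of $r-k$ standard unit vectors. The affine hull of $Q$ is defined by $r-k$ equations, whose normals are each orthogonal to all of this basis except one element of $E$. Within the affine hull, each facet is defined by a normal orthogonal to $E$ and to $k-1$ independent differences of vertices of that facet.

In both cases the normal is orthogonal to $r-1$ linearly independent vectors in $\{0,\pm1\}^r$. By Cramer's rule we may take its entries to be, up to sign, the maximal minors of the matrix that these vectors form. Hadamard's inequality bounds the minors by $r^{r/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $P_I=\emptyset$, then $0\cdot x\le0$ followed by $0\cdot x\le-1$ is a ladder of length $1$, and Claim~\ref{cl:ladder} gives $P^{(n+2)}=\emptyset$. Otherwise, describe $P_I$ by Claim~\ref{cl:coefficients} with $r=n$. By Claim~\ref{cl:depth}, every inequality in this description holds on $P^{(n+33n^2)}$. In both cases $\rk(P)\le34n^2$.
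\end{proof}

\begin{remark}
The bound $14n$ in Lemma~\ref{lem:scaling} cannot be replaced by $o(n)$. The proof above would then give $\rk(P)\le o(n^2)+O(n\log n)$, contradicting \cite{RS17}.
\end{remark}

\section{Application to weight reduction}\label{sec:weights}

To prove Theorem~\ref{thm:weights} we have to find the approximations efficiently. We use two published results on basis reduction.
\begin{itemize}
\item[(R1)] Given a rational basis of a lattice in $\R^D$, the LLL algorithm \cite{LLL82} finds in polynomial time a basis $y_1,\ldots,y_D$ such that every vector $y=\sum_ix_iy_i$ satisfies $|x_i|\,\|y_i\|_2\le3^D\|y\|_2$ for all $i$. This follows from Babai's theorem \cite{Bab86} that, in a reduced basis, the angle between each vector and the span of the others has sine at least $(\sqrt2/3)^D$.
\item[(R2)] Given $v\in\Q^n$ and a rational $0<\theta<1$, one can find in polynomial time $z\in\Z^n$ and an integer $1\le q\le2^{n(n+1)/4}\theta^{-n}$ with $\|qv-z\|_\infty\le\theta$ \cite[Proposition 1.39]{LLL82}.
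\end{itemize}

The case $w=0$ is trivial, so after clearing denominators we assume that $w\in\Z^n$ is nonzero. Let $M=\|w\|_\infty$ and $u=w/M$, and define $I_s$ and $\delta_s$ as in Section~\ref{sec:main}. Set
\[
D=n+1,\qquad\eps=\frac1{10N},\qquad\eta=3^{-4D}\eps.
\]
An \emph{approximation at scale $s$} is a pair $(\lambda,c)\in I_s\times\Z^n$ with $\|\lambda u-c\|_\infty\le\eps$.

\begin{claim}\label{cl:find}
There is a procedure, running in time polynomial in $s$ and the input length, that either returns an approximation at scale $s$ or fails. It succeeds whenever $s\ge2D$ and $\delta_{s-2D}<\eta$.
\end{claim}

\begin{proof}
If $s<2D$, report failure. Otherwise let $\sigma=s-2D$ and apply (R1) to the lattice
\[
\Lambda=\Bigl\{\Bigl(\frac{\lambda}{3^\sigma},\ \frac{\lambda u-z}{\eta}\Bigr):\ \lambda\in\Z,\ z\in\Z^n\Bigr\}\subseteq\R^D.
\]
Each basis vector $y_i$ comes from a pair $(\lambda,z)$, and we choose its sign so that $\lambda\ge0$. For each such pair with $1\le\lambda\le3^s$, let $h=\lfloor3^s/\lambda\rfloor$. Then $3^s/2<h\lambda\le3^s$, so $h\lambda\in I_s$. Return $(h\lambda,hz)$ if it is an approximation at scale $s$, and fail if no basis vector gives one.

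Suppose that $\delta_\sigma<\eta$. Then $\Lambda$ contains a vector $y$ whose first coordinate lies in $(1/2,3/2)$ and whose other coordinates lie in $(-1,1)$. In particular $\|y\|_2\le D$. Write $y=\sum_ix_iy_i$ with integers $x_i$. Some summand $x_iy_i$ has first coordinate at least $1/(2D)$. Let $(\lambda,z)$ be the pair of this $y_i$. Then $x_i\ge1$, $\lambda\ge1$, and
\[
\frac1{x_i}\le\frac{2D\lambda}{3^\sigma},\qquad\|y_i\|_2\le\frac{D3^D}{x_i}.
\]
The second inequality gives $\lambda\le D3^{D+\sigma}\le3^s$, so this pair is examined. Together with $2D^2\le3^D$, the two inequalities give
\[
\|\lambda u-z\|_\infty\le\eta\|y_i\|_2\le\frac{2D^23^D\eta\lambda}{3^\sigma}\le\frac{3^{4D}\eta\lambda}{3^s}=\frac{\eps\lambda}{3^s}.
\]
Multiplying by $h\le3^s/\lambda$ shows that $(h\lambda,hz)$ is an approximation at scale $s$.
\end{proof}

Let $T$ be the scale with $M\in I_T$. Run the procedure at the scales $0,\ldots,T-1$, and use the approximation $(M,w)$ at scale $T$. By Claims~\ref{cl:scales} and~\ref{cl:find}, the number $B$ of failures satisfies
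\begin{equation}\label{eq:failures}
B\le2D+n\log_2(1/\eta),\qquad\text{and hence}\qquad4^B\le2^{O(n^2)}N^{2n}.
\end{equation}
Call $b\in\Z^n$ \emph{short} if $\|b\|_1\le N$. The next claim builds a rational weight vector whose size depends only on the number of failures.

\begin{claim}\label{cl:compress}
One can compute in polynomial time a vector $v\in\Q^n$ with $\|v\|_\infty\le4^{B+1}$ such that, for every short $b$,
\begin{itemize}
\item if $w\cdot b=0$, then $v\cdot b=0$;
\item if $w\cdot b>0$, then $v\cdot b\ge1$.
\end{itemize}
\end{claim}

\begin{proof}
Let $p_1<\cdots<p_m=T$ be the scales at which we have approximations, and let $(\lambda_i,c_i)$ be the approximation at scale $p_i$. Thus $c_m=w$. For $i\ge2$ let $k_i=p_i-p_{i-1}-1$, so that $B=p_1+\sum_{i\ge2}k_i$. Every short $b$ satisfies
\begin{equation}\label{eq:close}
|c_i\cdot b-\lambda_i\,u\cdot b|\le\frac1{10}.
\end{equation}
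Since $c_i\cdot b$ is an integer, it vanishes if $w\cdot b=0$, and it is nonnegative if $w\cdot b>0$.

Define $f_1=c_1$, and $f_i=c_i-(\lambda_i/\lambda_{i-1})c_{i-1}$ for $i\ge2$. We have $\lambda_i/\lambda_{i-1}<3^{k_i+2}$, so \eqref{eq:close} gives
\begin{equation}\label{eq:block}
|f_i\cdot b|<\frac{1+3^{k_i+2}}{10}\le3^{k_i}\qquad\text{for $i\ge2$ and short $b$.}
\end{equation}
Let $J=\{1\}\cup\{i\ge2:k_i\ge1\}$, and set
\[
\mu_i=\prod_{j\in J,\ j>i}(1+3^{k_j}),\qquad v=\sum_{i\in J}\mu_if_i.
\]
All these numbers have polynomial bit length. By \eqref{eq:block} and telescoping, for $i\in J$ and short $b$,
\begin{equation}\label{eq:tail}
\sum_{j\in J,\ j>i}\mu_j|f_j\cdot b|\le\sum_{j\in J,\ j>i}\mu_j3^{k_j}=\mu_i-1.
\end{equation}

Let $b$ be short. If $w\cdot b=0$, then every $c_i\cdot b$ vanishes, and so does $v\cdot b$. If $w\cdot b>0$, let $i$ be the first index with $c_i\cdot b\ne0$, which exists because $c_m=w$. Then $f_j\cdot b=0$ for $j<i$, and $f_i\cdot b=c_i\cdot b\ge1$. By \eqref{eq:block}, either $i=1$ or $k_i\ge1$, so $i\in J$. Now \eqref{eq:tail} gives $v\cdot b\ge\mu_i-(\mu_i-1)=1$.

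It remains to bound $v$. Standard unit vectors are short, so \eqref{eq:tail} gives $\|v\|_\infty\le\mu_1(\|c_1\|_\infty+1)$. Since $1+3^k\le4^k$ for $k\ge1$, we have $\mu_1\le4^{B-p_1}$. The integer $\|c_1\|_\infty$ is at most $\lambda_1+\eps$, so $\|c_1\|_\infty+1\le\lambda_1+1\le3^{p_1+1}$. Hence $\|v\|_\infty\le4^{B+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Apply (R2) to the vector $v$ of Claim~\ref{cl:compress} with $\theta=1/(2N)$, and output $\bar w=z$. For every short $b$, the integer $\bar w\cdot b$ is within $1/2$ of $q\,v\cdot b$. It is therefore zero if $w\cdot b=0$ and positive if $w\cdot b>0$. Replacing $b$ by $-b$ handles the case $w\cdot b<0$. Finally, by \eqref{eq:failures},
\[
\|\bar w\|_\infty\le2^{n(n+1)/4}(2N)^n\,4^{B+1}+1\le2^{O(n^2)}N^{3n}.\qedhere
\]
\end{proof}

Etscheid, Kratsch, Mnich and R\"oglin \cite{EKMR17} used the Frank--Tardos theorem to compress a Knapsack instance with $n$ items to $O(n^4)$ bits. Their argument now gives a cubic bound.

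\begin{corollary}
An instance of the Knapsack decision problem with $n$ items can be reduced, in deterministic polynomial time, to an instance of $O(n^3)$ bits with the same set of solutions.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:weights} with $N=n+1$ to the vector formed by the weights and the capacity, and to the vector formed by the profits and the target. Each comparison of a subset sum with the capacity or the target is preserved, and each of the $2n+2$ new numbers has $O(n^2)$ bits.
\end{proof}

\begin{remark}
The exponent of $N$ in Theorem~\ref{thm:weights} has the right order. Let $N\ge2$ and $w_i=(N-1)^{i-1}$. The relations $w_{i+1}=(N-1)w_i$ are given by short vectors, so every valid $\bar w$ is a positive integer multiple of $w$. For $n\ge2$ and $N\ge2^n$, the bit length in Theorem~\ref{thm:weights} is therefore optimal up to a constant factor.
\end{remark}

\begin{question}
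Can the factor $2^{O(n^2)}$ in Theorem~\ref{thm:weights} be reduced to $n^{O(n)}$ while keeping polynomial running time?
\end{question}

\section{Generalizing the Main Theorem to low-dimensional sets}\label{sec:dim}

In Claim~\ref{cl:depth} the dimension of $P$ appears only linearly, and the quadratic term depends only on the number of variables in the inequality. An integer hull of small dimension can be described by inequalities with few variables each, which leads to the following bound.

\begin{theorem}\label{thm:dim}
Let $P\subseteq[0,1]^n$ be a compact convex set of dimension $d$ whose integer hull is nonempty and has dimension $k$. Then
\[
\rk(P)\le d+33(k+1)^2.
\]
\end{theorem}

For $J\subseteq\{1,\ldots,n\}$, let $\pi_J$ be the projection onto the coordinates in $J$.

\begin{claim}\label{cl:projection}
Let $P$ be as in Theorem~\ref{thm:dim}. If $1\le|J|\le r$, then $\pi_J\bigl(P^{(d+33r^2)}\bigr)=\pi_J(P_I)$.
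\end{claim}

\begin{proof}
The set $\pi_J(P_I)$ is the convex hull of a nonempty subset of $\{0,1\}^J$. By Claim~\ref{cl:coefficients}, it is described by inequalities in at most $r$ variables, with integer coefficients of absolute value at most $r^{r/2}$. Viewed as inequalities on $\R^n$, they hold on $P_I$, and so by Claim~\ref{cl:depth} they hold on $P^{(d+33r^2)}$. The reverse inclusion holds because every closure contains $P_I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Choose a set $J$ of $k$ coordinates such that $\pi_J$ is injective on the affine hull of $P_I$. Let $x\in P^{(d+33(k+1)^2)}$. By Claim~\ref{cl:projection}, for each $j\in\{1,\ldots,n\}$ there is a point $y^j\in P_I$ that agrees with $x$ on $J\cup\{j\}$. These points have the same image under $\pi_J$, so they are all equal. Their common value agrees with $x$ in every coordinate, and hence $x\in P_I$.
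\end{proof}

\begin{remark}
Both terms in Theorem~\ref{thm:dim} are needed. The polytopes of \cite{RS17} in $[0,1]^k$ contain integer points and have rank $\Omega(k^2)$. For the linear term, let $d\ge2$ and let $Q\subseteq[0,1]^{d-1}$ be the polytope of \cite{CCH89}, which has no integer points and has rank $d-1$. The pyramid $P=\conv\bigl(\{0\}\cup(Q\times\{1\})\bigr)$ has integer hull $\{0\}$, and $P^{(t)}\supseteq Q^{(t)}\times\{1\}$ for every $t$. Thus $\rk(P)\ge d-1$.

Consequently, for $1\le k\le d$, the largest rank of a polytope in a unit cube that has dimension at most $d$ and a nonempty integer hull of dimension at most $k$ is $\Theta(d+k^2)$.
\end{remark}

We have not tried to optimize the constants. Let $R(n)$ be the largest Chv\'atal rank of a polytope in $[0,1]^n$.

\begin{question}
Does $R(n)/n^2$ converge, and if so, to what limit?
\end{question}

\end{document}
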